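\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}

\title{Smooth Reeb flows on the five-sphere with finitely many but more than three simple orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Reeb flow on the three-sphere with finitely many simple orbits has exactly two, and both are nondegenerate. We show that the analogous statements fail in the next dimension. For every $N\ge5$ we construct a $C^\infty$ strictly convex hypersurface in $\R^6$ with exactly $N$ simple Reeb orbits, $N-3$ of which are degenerate, and a $C^\infty$ Hamiltonian diffeomorphism of $\C P^2$ with exactly $N$ periodic points. This disproves the ``$n$ or infinity'' conjecture, and the Hofer--Zehnder conjecture with fixed points counted geometrically, in the lowest dimension where they can fail. The construction only needs a Hamiltonian action of a two-torus with isolated fixed points. For example, it also applies to Finsler metrics on $S^3$ and $S^4$.
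\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Let $\alpha$ be a contact form on a closed manifold. A {\em Reeb orbit} is a periodic orbit of its Reeb vector field, and it is {\em simple} if it is embedded. It is {\em nondegenerate} if $1$ is not an eigenvalue of its linearized return map, and {\em totally degenerate} if $1$ is the only eigenvalue. A star-shaped hypersurface in $\R^{2n}$ always carries the restriction of the standard Liouville form. In this paper ``smooth'' means $C^\infty$.

\begin{example}
The ellipsoid $\{\sum c_i|z_i|^2=1\}\subset\C^n$, with $c_i/c_j$ irrational for $i\ne j$, has exactly $n$ simple Reeb orbits. These orbits and all of their covers are nondegenerate.
\end{example}

When $n=2$, this example has the only possible finite number of orbits. Hofer, Wysocki and Zehnder \cite{HWZ} proved that a strictly convex hypersurface in $\R^4$ has two or infinitely many simple Reeb orbits. Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu extended this to all contact forms with torsion first Chern class on closed connected three-manifolds \cite{CGHHL2}. They also showed that a contact form on a closed three-manifold with exactly two simple Reeb orbits is nondegenerate \cite{CGHHL}.

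Both statements have been conjectured to persist in higher dimensions. The {\em $n$ or infinity conjecture} asserts that a smooth star-shaped hypersurface in $\R^{2n}$ has exactly $n$ or infinitely many simple Reeb orbits; see \cite[\S1.1]{CGG2} for its history. It is also conjectured that finiteness forces nondegeneracy; see \cite[Conj.~2]{LO} and \cite{AM}. The evidence is strongest for convex hypersurfaces in $\R^6$. There are always at least three simple Reeb orbits \cite{WHL}, and in the nondegenerate case there are three or infinitely many \cite[Cor.~B]{CGG2}. Our main result is that the conjectures nevertheless fail in $\R^6$.

\begin{theorem}\label{thm:reeb}
For every $N\ge5$ there is a smooth strictly convex hypersurface in $\R^6$ with exactly $N$ simple Reeb orbits. Three of these are nondegenerate, and the others are totally degenerate. The hypersurface can be chosen arbitrarily $C^\infty$-close to the unit sphere.
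\end{theorem}

There is a parallel question for maps. Franks \cite{Fr} proved that a Hamiltonian diffeomorphism of $S^2$ has two or infinitely many periodic points. Hofer and Zehnder \cite[p.~263]{HZ} conjectured that in any dimension, a Hamiltonian diffeomorphism with more fixed points than the Arnold conjecture requires has infinitely many periodic points. Shelukhin \cite{Sh} proved this for $\C P^n$ and other manifolds when each fixed point is weighted by the dimension of its local Floer homology, and he asked how to treat fixed points of weight zero. The weights cannot be dropped:

\begin{theorem}\label{thm:ham}
For every $N\ge5$ there is a smooth Hamiltonian diffeomorphism of $\C P^2$ with exactly $N$ periodic points, all of which are fixed.
\end{theorem}

Both theorems are special cases of the following.

\begin{theorem}\label{thm:general}
Let $M$ be a closed connected symplectic manifold with a Hamiltonian action of a two-torus. Assume that the action has finite kernel and a finite number $N_0$ of fixed points. Let $\ell\ge2$.
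\begin{description}
\item{(a)} There is a smooth Hamiltonian diffeomorphism of $M$ with exactly $N_0+\ell$ periodic points, all of which are fixed.
\item{(b)} Suppose that $M=Y/S^1$, where $S^1$ acts freely by the Reeb flow of a contact form $\alpha$ on $Y$, and $d\alpha$ descends to the symplectic form. Suppose that the torus action is induced by an action on $Y$ preserving $\alpha$. Then there are contact forms defining $\ker\alpha$, arbitrarily $C^\infty$-close to $\alpha$, with exactly $N_0+\ell$ simple Reeb orbits, $\ell$ of which are totally degenerate.
\end{description}
\end{theorem}

\begin{corollary}\label{cor:all}
Let $n\ge3$ and $\ell\ge2$. There is a smooth strictly convex hypersurface in $\R^{2n}$ with exactly $n+\ell$ simple Reeb orbits. There is also a smooth Finsler metric on $S^n$ with exactly $2\lceil n/2\rceil+\ell$ prime closed geodesics.
\end{corollary}

By \cite{HWZ,CGHHL2}, both statements are false for $n=2$. Katok's Finsler metrics on $S^n$ have $2\lceil n/2\rceil$ prime closed geodesics \cite{Ka,Zi}.

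\begin{remark}
Our method does not give the case $N=4$ of Theorems~\ref{thm:reeb} and \ref{thm:ham}, and it says nothing about real analytic systems.
\end{remark}

\subsection{Outline of the proofs}

Near a free orbit of the torus, we begin with a linear flow on $T^*\T^2$ of irrational slope, generated by a momentum $v$. We will change $v$ on a compact set so as to create $\ell$ critical points and no other periodic orbits.

Let $t$ and $x$ be coordinates on $\T^2$ along and across the flow. If a Hamiltonian depends on the momenta only through $v$, and increases with $v$, then its orbits still project to lines of irrational slope. In \S\ref{sec:model} we construct a family $H_s$ of such Hamiltonians. As $s\to\infty$ they develop critical points of the form
\begin{equation}\label{eq:germ}
\pm t^2+vx^2+E(v),
\end{equation}
where $E$ is increasing and flat at $0$. These critical points come in lines, because $H_s$ does not depend on the other momentum $p$. To isolate them, and to obtain compact support, we let $s$ depend on $p$.

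This could create a twist, and hence periodic orbits. To prevent it we solve the Hamilton--Jacobi equation exactly, which involves two difficulties.

First, the volume between two level sets of $H_s$ must not depend on $s$. The singular contributions of the critical points to this volume must therefore cancel. We arrange this by building $E$ from a function holomorphic in a half-plane (Lemma~\ref{lem:cancel}).

Second, the higher order errors vary with the energy on very small scales, so they cannot be removed by a smooth function of the energy. However $E^{-1}$ magnifies these scales, and the errors can be removed by a smooth function of $v$ placed near a critical point (Lemma~\ref{lem:counter}).

On a two-torus the small divisors leave very little room. The shape \eqref{eq:germ} is chosen so that each step of the iteration in \S\ref{sec:step} gains a power of the width of the region where $E$ is being changed. We let $E$ become flat so slowly that finitely many steps suffice at each scale.

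\subsection{Related constructions}

Slowing down a linear flow on a torus until it stops is the classical construction of Stepanoff flows \cite{Ox}. Taking limits of systems conjugate to a rotation goes back to Anosov and Katok \cite{AK}, although we use a badly approximable frequency. The volume constraint is that of Duistermaat and Heckman \cite{DH}. The use of counterterms follows Moser \cite{Mo}, and the small divisor estimate is in the spirit of R\"ussmann \cite{Ru}. The passage from Hamiltonian flows to Reeb flows and Finsler metrics is as in \cite{Ka,Zi}.

Hamiltonian plugs produce flows with any prescribed finite number of periodic orbits \cite{Ci,AGZ}, but those flows are not asserted to be Reeb flows. The Reeb flows with many periodic orbits in \cite{AGZ} live on contact manifolds that vary with the number of orbits.

\begin{remark}
By \cite{Sh}, the extra fixed points in our examples on $\C P^2$ have trivial rational local Floer homology. The question in \cite[\S1.3]{CGHHL} about nondegeneracy of maps of $\C P^n$ with exactly $n+1$ periodic points is not addressed here.
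\end{remark}

\section{Preliminaries}

\subsection{A local statement}

Let $\T=\R^2/S\Z^2$, where $S$ is a large constant to be fixed in \S\ref{sec:cohom}. Let $a=(1,\sqrt2)$, and write $q=ta+(0,x)$. Thus $\partial_t=a$, and the area element is $dq=dt\,dx$. Our phase space is
\[
X=\T\times\R\times\R^2\ni(q,v,p).
\]
Here $v$ and $p_1$ are the momenta dual to $t$ and $x$. The variable $p_2$ is a parameter, needed only when $\dim M>4$. With $\nabla=(\partial_x,0)$, Hamilton's equations are
\[
\dot t=\partial_vH,\qquad \dot x=\partial_{p_1}H,\qquad \dot v=-\partial_tH,\qquad \dot p=-\nabla H .
\]
Constant solutions count as periodic solutions. Fix $\ell\ge2$ from now on.

\begin{theorem}\label{thm:local}
There is a smooth function $H$ on $X$, with $H-v$ compactly supported, whose only periodic solutions are $\ell$ constant ones. At each of them $p_2=0$, $dH=0$, and the Hessian of $H$ is $\pm2\,dt^2$.
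\end{theorem}

\subsection{Generating functions}

\begin{definition}
A smooth function $V(q,u,w)$ on $\T\times\R\times\R^2$ is a {\em generating function} if
\[
\Phi_V(q,u,w)=(q,v,p)=(q,\;u+\partial_tV,\;w+\nabla V)
\]
is a diffeomorphism onto $X$. In this case define $H_V=u\circ\Phi_V^{-1}$.
\end{definition}

\begin{lemma}\label{lem:gen}
\begin{description}
\item{(a)} If $V$ is a generating function, then each torus $\Phi_V(\T\times\{(u,w)\})$ is invariant under the flow of $H_V$, and $H_V$ has no periodic solutions.
\item{(b)} Suppose that $V=0$ for $|u|$ large, that $\|\partial_w\nabla V\|\le1/2$, and that
\begin{equation}\label{eq:schur}
\partial_uv-\partial_wv\,(\partial_wp)^{-1}\partial_up>0 .
\end{equation}
Then $V$ is a generating function.
\end{description}
\end{lemma}

\begin{proof}
(a) Differentiating $H_V(q,u+\partial_tV,w+\nabla V)=u$ in $t$ and $x$ shows that the flow is tangent to the tori. Differentiating in $u$ and $w_1$ shows that $t+\partial_uV$ and $x+\partial_{w_1}V$ have derivatives $1$ and $0$ along solutions. A solution of period $T>0$ would therefore give $Ta\in S\Z^2$, which is impossible.

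(b) For fixed $(q,u)$, the map $w\mapsto p$ is a diffeomorphism. Regard $v$ as a function of $(q,u,p)$. Its $u$-derivative is \eqref{eq:schur}, and $v=u$ for $|u|$ large.
\end{proof}

\subsection{Small divisors}

If $F$ is a smooth function on $\T$, let $\overline F$ be its mean. Let $\mc IF$ be the solution of $\partial_t\mc IF=F-\overline F$ with mean zero.

\begin{lemma}\label{lem:divisors}
Let $0<\ep\le1/2$ and $\ep\le\rho\le1$. If $\|(\ep\partial_t)^i(\rho\partial_x)^lF\|_{L^1}\le1$ for $i\le1$ and $l\le2$, then $|\mc IF|\le C\rho^{-1}\log(1/\ep)$.
\end{lemma}

\begin{proof}
The Fourier coefficient of $F$ at $n\in\Z^2$ is at most $C(1+\ep|n\cdot a|)^{-1}(1+\rho|n_2|)^{-2}$. For $K\ge1$, the numbers $n\cdot a$ with $|n_2|\le K$ include $0$ and are $(c/K)$-separated. Hence
\[
\sum_{n\ne0,\ |n_2|\le K}\frac1{|n\cdot a|\,(1+\ep|n\cdot a|)}\le CK\log(K/\ep).
\]
Apply this with $K=2^i/\rho$, multiply by $4^{-i}$, and sum over $i\ge0$.
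\end{proof}

\section{The model Hamiltonians}\label{sec:model}

In this section we construct the Hamiltonians $H_s(q,v)$, for $s\ge1$. They depend on a sequence of integers $(k_j)_{j\ge1}$, which will be chosen in \S\ref{sec:limit}. Call the sequence {\em admissible} if it is nondecreasing and $10\le k_j\le10+\log_2j$.

By {\em stage $j$} we mean the interval $s\in[j,j+1]$. At stage $j$ we write $\ep=2^{-j}$. The notation $A\lesssim B$ means $A\le Cj^CB$, where $C$ may depend on the derivatives being estimated, but {\em not on $j$ or on the admissible sequence}. We write $A\approx B$ if $A\lesssim B\lesssim A$.

\subsection{The profile}\label{sec:profile}

Let $m_1>0$ be a small constant, and let $m_{j+1}=(1-1/k_j)m_j$. Then
\begin{equation}\label{eq:mass}
m_1(9/10)^{j-1}\le m_j\le m_1\exp(-(j-1)/k_j).
\end{equation}
In particular $\sum j^Cm_j$ converges for each $C$, uniformly over admissible sequences. At stage $j$, put $\rho=\ep^{1/2}m_1/m_j$. This number lies in $[\ep^{1/2},1]$ and decreases with $j$.

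Write $\delta[\sigma]$ for the unit mass at $\sigma$. Define positive measures on $(0,\infty)$ by
\[
\mathfrak m_j=m_j\,\delta[2^{-j}]+\sum_{i<j}\frac{m_i}{k_i}\,\delta[2^{k_i-i-1}],
\]
and let $\mathfrak m_s$ be affine in $s$ at each stage. Using the principal square root, define for $e\in\R$
\[
f_s(e)=\Re\int\frac{d\mathfrak m_s(\sigma)}{\sqrt{e+\ii\sigma}},\qquad
\Theta_s(e)=\int_0^1f_s(e\tau^2)\,d\tau,\qquad N_s(e)=e\,\Theta_s(e)^2 .
\]
Then $f_s>0$ and $f_s=\Theta_s+2e\Theta_s'$. Consequently $N_s'=\Theta_sf_s>0$, and
\begin{equation}\label{eq:measure}
|v|^{-1/2}\,dv=|e|^{-1/2}f_s(e)\,de\qquad\text{when }v=N_s(e).
\end{equation}

By \eqref{eq:mass}, $\int\log(2+1/\sigma)\,d\mathfrak m_s\le Cm_1$. So on any set $0<e_1\le|e|\le3$, the functions $f_s,\Theta_s$ and their $e$-derivatives are bounded by constant multiples of $m_1$, uniformly in $s$. Fix $m_1$ so that $\Theta_s\le1$ for $2\le|e|\le3$. Let $\zeta$ be a cutoff function, monotone on each half-line, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. Put
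\[
n_s(e)=\zeta(e)N_s(e)+(1-\zeta(e))e .
\]
Since $\zeta'\cdot(N_s-e)\ge0$, this is an increasing diffeomorphism of $\R$. The {\em profile} is its inverse $E_s=n_s^{-1}$. Note that $E_s(v)=v$ for $|v|\ge3$.

\begin{lemma}\label{lem:profile}
At stage $j$, let $|v|\le4$ and $e=E_s(v)$. Put $r=\ep+|e|$, $h=m_j^2+|v|$ and $W=\ep m_jh^{-1/2}$. Then for $l\ge0$:
\begin{description}
\item{(a)} $E_s'\approx r/h\gtrsim\rho^2$ and $|\partial_v^lE_s|\lesssim rh^{-l}$. Also $|\partial_v^l\partial_s^iE_s|\lesssim Wh^{-l}$ for $i\ge1$.
\item{(b)} If $|e|\le2$, then $f_s\approx(h/r)^{1/2}$, and $|\partial_e^l\partial_s^if_s|\lesssim f_s\,r^{-l}$ for $i\ge0$.
\item{(c)} If $|e|\le2$, then $(\partial_sE_s)(v)f_s(e)=\Re Z(e)$. Here $Z$ is holomorphic near the closed upper half-plane and depends only on the stage. It satisfies $|Z^{(l)}(e)|\lesssim\ep m_j(\ep+|e|)^{-1/2-l}$ on that half-plane, and $\overline{Z(-e)}=-\ii Z(e)$ for real $e$.
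\end{description}
\end{lemma}

\begin{proof}
Stage $1$ is a fixed smooth family, so for the estimates we may assume $j\ge2$. We may also assume $|e|\le3$. Let $i$ be the largest integer in $[1,j-1]$ with $2^{-i}\ge r$, or $i=1$ if there is none. Put $m=m_i$.

The atom of $\mathfrak m_s$ with index $i$ has mass $\approx m$, and lies at a point $\sigma\ge r$ with $\sigma\approx r$. Thus $f_s\gtrsim mr^{-1/2}$. An atom with index $i'<i$ lies above $2^{-i'}$ and has mass at most $(10/9)^{i-i'}m$. The remaining atoms have total mass $m$ and lie above $\ep/2$. Summing gives $|f_s^{(l)}|\lesssim mr^{-1/2-l}$.

The same upper and lower bounds follow for $\Theta_s$, because $\tau^2/(\ep+|e|\tau^2)\le1/r$ and $\int_0^1(\ep+|e|\tau^2)^{-1/2}d\tau\lesssim r^{-1/2}$. Hence
\begin{equation}\label{eq:n}
h\approx m^2,\qquad n_s'\approx h/r,\qquad |n_s^{(l)}|\lesssim hr^{-l}.
\end{equation}
Also $r/m^2\gtrsim\ep/m_j^2$, because $(10/9)^2<2$.

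We now differentiate in $s$. The signed measure $\mathfrak m_{j+1}-\mathfrak m_j$ annihilates both $1$ and $\log\sigma$. In the variable $\log\sigma$ it is therefore the second derivative of a tent function $\Psi$. We have $0\le\Psi\le m_j$, and $\Psi$ is supported where $\ep/2\le\sigma\le2^{k_j}\ep$. The kernel $\theta=\int_0^1(e\tau^2+\ii\sigma)^{-1/2}d\tau$ is homogeneous of degree $-1/2$ in $(e,\sigma)$, so
\[
\sigma\partial_\sigma\theta=-\tfrac12(\theta+2e\partial_e\theta)=-\tfrac12(e+\ii\sigma)^{-1/2}.
\]
Integrating by parts twice gives
\begin{equation}\label{eq:dtheta}
\partial_s\Theta_s=\Re\,\frac\ii4\int\Psi\,(e+\ii\sigma)^{-3/2}\,d\sigma .
\end{equation}
Thus $|\partial_e^l\partial_s\Theta_s|\lesssim\ep m_jr^{-3/2-l}$, while $\partial_s^2\Theta_s=0$. This proves (b), and shows that
\begin{equation}\label{eq:dn}
|\partial_e^l\partial_s^{i'}n_s|\lesssim (W/r)\,h\,r^{-l}\qquad(i'\ge1).
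\end{equation}
Since $W\le\ep\le r$, part (a) follows from \eqref{eq:n} and \eqref{eq:dn} by differentiating the inverse function.

Finally, for $|e|\le2$ we have $(\partial_sE_s)f_s=-f_s\,\partial_sN_s/N_s'=-2e\,\partial_s\Theta_s$. By \eqref{eq:dtheta}, part (c) holds with
\[
Z(e)=-\frac{\ii e}2\int\Psi\,(e+\ii\sigma)^{-3/2}\,d\sigma .
\]
The symmetry of $Z$ comes from $(-e-\ii\sigma)^{-3/2}=-\ii(e+\ii\sigma)^{-3/2}$.
\end{proof}

\subsection{The level sets}

Fix an even function $\chi_1:\R\to[0,1]$, supported in $(-2,2)$ and equal to $1$ exactly on $[-1,1]$. We require that $1-\chi_1(t)=\exp(-1/(t-1))$ for $t$ slightly larger than $1$. Put $\chi=\chi_1(t)\chi_1(x)$. Then
\begin{equation}\label{eq:chi}
|\partial^\beta\chi|\lesssim1-\chi+\ep\qquad(\beta\ne0).
\end{equation}
Indeed, near $t=1$ a derivative of $\chi_1$ is at most a power of $1/(t-1)$ times $1-\chi_1$. This power is $\lesssim1$ if $1-\chi_1\ge\ep^2$, and otherwise the product is at most $C\ep$.

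Fix a smooth function $P(t,x,v)$, compactly supported in $(-4,4)^2\times\R$, and equal to $t^2+vx^2$ on $[-3,3]^2\times[-4,4]$. We can arrange that $\partial_vP\ge0$ for $|v|\le4$ and, by cutting off slowly in $v$, that $\partial_vP\ge-1/2$ everywhere. Put
\[
\Gamma_s(t,x,v)=v+P+\chi\cdot(E_s(v)-v).
\]

Choose disjoint boxes $\mc B_1,\dots,\mc B_\ell\subset\T$ with centers $q_1,\dots,q_\ell$. Identify $\mc B_1$ with $[-4,4]^2$ using the coordinates $(t,x)$ centered at $q_1$. For $i\ge2$, identify $\mc B_i$ with $[-4,4]^2$ using the coordinates $(t,(\ell-1)x)$ centered at $q_i$. Define
\[
G_s(q,v)=\begin{cases}\Gamma_s(q,v),&q\in\mc B_1,\\ -\Gamma_s(q,-v),&q\in\mc B_2\cup\dots\cup\mc B_\ell,\\ v,&\text{otherwise.}\end{cases}
\]
Then $\mu:=\partial_vG_s>0$. Let $\gamma_s(q,\cdot)$ be the inverse of $G_s(q,\cdot)$. There is a constant $C_0\ge4$ such that $G_s=v$ for $|v|\ge C_0$. Everything below is trivial outside this range, so all estimates are understood for $|u|,|v|\le C_0+1$.

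Let $\mc U\subset\T$ be the union of the squares $[-3,3]^2$ in the $\ell$ boxes. At stage $j$ we use the weights $\mu$, $h$ and $W$, where
\[
h=m_j^2+|v|\ \text{ on }\mc U,\qquad h=1\ \text{ off }\mc U,\qquad W=\ep m_jh^{-1/2}.
\]
For functions that do not depend on $v$, the weights are evaluated at $v=\gamma_s(q,u)$. By Lemma~\ref{lem:profile}(a), changing $s$ within a stage changes $\mu$ by a factor $\approx1$, and
\begin{equation}\label{eq:weights}
\rho^2\lesssim\mu\lesssim1,\qquad \ep m_j\lesssim W\lesssim\ep\lesssim\mu h .
\end{equation}

Fix a smooth function $\vartheta$ on $\T$ which equals $t/2$ on each square of $\mc U$. Let $\mc D$ consist of the vector fields
\[
\ep\partial_u,\qquad\ep\partial_t,\qquad\rho\partial_x,\qquad\mc E=u\partial_u+\vartheta\partial_t,\qquad\beta\partial_t,
\]
where $\beta$ is any fixed smooth function on $\T$ vanishing on $\mc U$, together with the partial derivatives in whichever of $s,w,p$ are present.

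\begin{definition}
Given a weight $\eta$, write $F=O_*(\eta)$ if
\[
|\partial_v^iD_1\cdots D_lF|\lesssim\eta h^{-i}
\]
for all $i,l\ge0$ and all $D_1,\dots,D_l\in\mc D$.
\end{definition}

These classes multiply in the obvious way. For a function $c(u,w)$ and a constant $\eta$, the condition $c=O_*(\eta)$ says that $|\partial_u^l\partial_w^\beta c|\lesssim\eta(\ep+|u|)^{-l}$.

\begin{lemma}\label{lem:level}
\begin{description}
\item{(a)} $\mu=O_*(\mu)$ and $\partial_sG_s=O_*(W)$.
\item{(b)} $D\gamma_s=O_*(h)$ for every $D\in\mc D$, and $\partial_s\gamma_s=O_*(W/\mu)$.
\item{(c)} On each level set $v=\gamma_s(q,u)$, we have $\int_\T(W/\mu)\,dq\lesssim\ep m_j$.
\end{description}
\end{lemma}

\begin{proof}
It suffices to work where $q\in\mc U\cap\mc B_1$ and $|v|\le4$. The other boxes are symmetric, and elsewhere $G_s$ is a fixed smooth function with $\mu\approx h\approx1$. In this region $G_s=t^2+G^\flat$, where
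\[
G^\flat=v(x^2+1-\chi)+\chi E_s(v),\qquad \mu=x^2+1-\chi+\chi E_s'(v).
\]
By \eqref{eq:chi} and \eqref{eq:weights}, the quantities $\rho|x|$ and $\rho^2$ and all derivatives of $\chi$ are $\lesssim\mu$. Together with Lemma~\ref{lem:profile}(a), this gives part (a) and $G^\flat=O_*(\mu h)$.

Put $F=G_s-u$. If $D\neq\mc E$, then $DF=O_*(\mu h)$, since $\ep\lesssim\mu h$. For the remaining vector field,
\[
\mc EF=t^2-u+\mc EG^\flat=F-G^\flat+\mc EG^\flat .
\]
As $F=0$ on the level set, in every case $D\gamma_s=\Phi_D(q,\gamma_s)$ for some $\Phi_D=O_*(h)$. If $\Phi=O_*(\eta)$, then
\[
D\big[\Phi(q,\gamma_s)\big]=(D\Phi+\Phi_D\,\partial_v\Phi)(q,\gamma_s),
\]
and the function in parentheses is again $O_*(\eta)$. By induction $\Phi(q,\gamma_s)=O_*(\eta)$. Applying this to $\Phi_D$ and to $-\partial_sG_s/\mu$ proves (b).

On the level set we have $x^2\le\mu$ and
\begin{equation}\label{eq:tt}
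|t^2-u|=|G^\flat|\lesssim\mu h .
\end{equation}
So the set of $q$ where $\mu$ and $h$ are within a factor $2$ of given numbers $\mu_0$ and $h_0$ has area $\lesssim\mu_0h_0^{1/2}$. It contributes $\lesssim\ep m_j$ to the integral in (c). The number of dyadic pairs $(\mu_0,h_0)$ that occur is $\lesssim1$.
\end{proof}

We will often use the following consequence of the chain rule.

\medskip
\noindent{\em Substitution rule.} Let $\Phi(q,v,p,u)=O_*(\eta)$, where $\eta$ is a constant times a product of powers of $\mu$ and $h$. Let $v_*$ and $p_*$ be functions of $(q,u,w)$, with $Dv_*=O_*(h)$ for all $D\in\mc D$ and $p_*-w=O_*(1)$. If the weights at $v_*$ and at $\gamma_s$ are comparable, then $\Phi(q,v_*,p_*,u)=O_*(\eta)$.

\medskip
The weights are always comparable off $\mc U$. Since $|\partial_v\mu|\lesssim\mu/h$, they are comparable on $\mc U$ when $|v_*-\gamma_s|\lesssim\ep^ch$, with $c>0$ fixed and $j$ large.

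\subsection{The cohomological equation}\label{sec:cohom}

\begin{lemma}\label{lem:cohom}
Let $\eta$ be a constant, and let $F=O_*(\eta W/\mu)$ be independent of $v$. Then
\[
\int_\T F\,dq=O_*(\eta\ep m_j),\qquad \mc IF=O_*(\eta\ep m_j/\rho),\qquad\nabla\mc IF=O_*(\eta m_j^3).
\]
\end{lemma}

\begin{proof}
Write $F_1=\mc EF+(\partial_t\vartheta)F$, which is in the same class as $F$. We have $u\partial_uF=F_1-\partial_t(\vartheta F)$. Hence $u\partial_u\int F\,dq=\int F_1\,dq$, and the first claim follows from Lemma~\ref{lem:level}(c) by induction.

Lemmas~\ref{lem:divisors} and \ref{lem:level}(c) give $|\mc IF|\lesssim\eta\ep m_j/\rho$. All members of $\mc D$ commute with $\mc I$ except for two kinds, for which
\[
\mc E\mc IF=\mc IF_1+\overline{\vartheta F}-\vartheta\overline F,\qquad \beta\partial_t\mc IF=\beta(F-\overline F).
\]
The terms on the right not involving $\mc I$ are $O_*(\eta\ep m_j)$, because $W/\mu\approx\ep m_j$ off $\mc U$. The second claim follows by induction. The third follows from the second, since $\ep m_j/\rho^2\approx m_j^3$.
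\end{proof}

Define
\[
A_s(u)=\int_\T(\gamma_s-u)\,dq .
\]
This function does not depend on $S$. The integration by parts above gives $A_s=O_*(1)$, and Lemma~\ref{lem:cohom} gives $\partial_sA_s=O_*(\ep m_j)$. In particular $|\partial_sA_s'|\lesssim m_j$. By \eqref{eq:mass}, $A_s'$ is bounded uniformly in $s$ and in the admissible sequence.

Now fix $S$ so large that there is a smooth function $b\ge0$ on $\T$, supported outside the boxes, with $\int b\,dq=1$ and $|bA_s'|\le1/2$. Put
\[
g_s=\gamma_s-bA_s,\qquad V_s=\mc I(g_s-u).
\]
Then $g_s-u$ has mean zero, and $\partial_ug_s=(1-bA_s')/\mu\ge1/(2\mu)$. So $V_s$ is a generating function, independent of $w$, which vanishes for $|u|\ge C_0$. We define $H_s=H_{V_s}$. This is a function of $(q,v)$, characterized by
\begin{equation}\label{eq:Hs}
H_s=G_s+b\,A_s(H_s).
\end{equation}
We have $\partial_sg_s=O_*(W/\mu)$, so Lemma~\ref{lem:cohom} gives
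\begin{equation}\label{eq:dV}
\nabla\partial_sV_s=O_*(m_j^3).
\end{equation}

\subsection{Averages over level sets}

The estimates so far allow each $u$-derivative to cost $\ep^{-1}$. The terms that we add to the Hamiltonian must be much more regular than this.

\begin{definition}
A function is {\em tame of size $\eta$} if each of its ordinary partial derivatives, including the function itself, is $\lesssim\eta\,m_j^{-C}$. Here the exponent $C$ depends only on the order of the derivative.
\end{definition}

For example, $G_s-v$ is tame of size $1$, and $\partial_sG_s$ is tame of size $\ep$, by Lemma~\ref{lem:profile}(a).

Let $\widetilde\chi=\chi_1(2t)\chi_1(2x)$ on $\mc B_1$, extended by zero. Let $\mathsf k(y)=y^{-1/2}\chi_1(2\sqrt y)$ for $y>0$, and $\mathsf k(y)=0$ for $y\le0$. Define
\[
\widehat\psi(e)=\psi(N_s(e))f_s(e),\qquad \mc AF(z)=\int_0^1\frac{F(z\tau)\,d\tau}{\sqrt{\tau(1-\tau)}} .
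\]

\begin{lemma}\label{lem:average}
Let $\psi(v)$, possibly depending on parameters, be tame of size $\eta$. Let $\chi_*$ be either $\chi$ or $\widetilde\chi$. For $|u|\le1/8$, the function
\[
\int_{\mc B_1}\frac{\chi_*\,\psi(\gamma_s)}\mu\,dq-(\mathsf k*\mc A\widehat\psi)(u)
\]
is tame of size $\eta$.
\end{lemma}

\begin{proof}
On the support of $\chi-\widetilde\chi$ we have $|x|\ge1/2$ or $|t|\ge1/2$. In either case $\mu\gtrsim1$, using \eqref{eq:tt} in the second. Implicit differentiation then shows that $\gamma_s$ is tame there. So we may assume that $\chi_*=\widetilde\chi$.

On the support of $\widetilde\chi$, the value $v=\gamma_s$ solves
\[
vx^2+E_s(v)=z,\qquad z=u-t^2\in[-9/8,1/8].
\]
This equation defines $v$ for all $x\in\R$, and $e=E_s(v)$ lies between $0$ and $z$. Removing the cutoff $\chi_1(2x)$ changes the $x$-integral by a tame function, since on $|x|\ge1/2$ the integrand is tame with decay $x^{-2}$. For $z\ne0$, we change variables from $x$ to $v$, and then use \eqref{eq:measure}:
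\[
\int_\R\frac{\psi(v)\,dx}{x^2+E_s'(v)}=\int\frac{\psi(v)\,|dv|}{\sqrt{v(z-e)}}=\int\frac{\widehat\psi(e)\,|de|}{\sqrt{e(z-e)}}=\mc A\widehat\psi(z).
\]
Multiply by $\chi_1(2t)$, integrate in $t$, and substitute $y=t^2$.
\end{proof}

The next lemma is the cancellation between the two signs in \eqref{eq:germ}.

\begin{lemma}\label{lem:cancel}
The function $\partial_sA_s$ is tame of size $\ep$.
\end{lemma}

\begin{proof}
For $|u|\ge1/8$ this follows from $\partial_sA_s=O_*(\ep m_j)$. Assume that $|u|\le1/8$. The boxes $\mc B_2,\dots,\mc B_\ell$ together have the same area as $\mc B_1$, so
\[
\partial_sA_s(u)=I(-u)-I(u),\qquad I(u)=\int_{\mc B_1}\frac{\chi\,(\partial_sE_s)(\gamma_s)}\mu\,dq .
\]
By Lemmas~\ref{lem:average} and \ref{lem:profile}(c), $I=\Re(\mathsf k*Z_1)$ up to a tame function of size $\ep$, where $Z_1=\mc AZ$. The function $Z_1$ is holomorphic near the closed upper half-plane and satisfies $\overline{Z_1(-z)}=-\ii Z_1(z)$ for real $z$. Its derivatives are $\lesssim\ep m_j$ on the part of that half-plane where $|z|\ge1/8$. Thus, up to a tame function of size $\ep$,
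\begin{align*}
I(u)-I(-u)&=\Re\int_0^\infty\mathsf k(y)\big(Z_1(u-y)+\ii Z_1(u+y)\big)\,dy\\
&=\Re\ \ii\int_\R Z_1(u+y)\,y^{-1/2}\,\chi_1(2\sqrt{|y|})\,dy .
\end{align*}
In the last line, $y^{-1/2}$ is the branch holomorphic in the upper half-plane, which equals $-\ii|y|^{-1/2}$ for $y<0$.

The cutoff equals $1$ on $[-1/4,1/4]$. By Cauchy's theorem we can replace this segment by the upper semicircle with the same endpoints. On the new contour $|u+y|\ge1/8$, so all derivatives of the integral are $\lesssim\ep m_j$.
\end{proof}

We now show that any function of the energy in our class is the average of a tame function.

\begin{lemma}\label{lem:counter}
Let $s=s(w)\in[j,j+1]$ have all derivatives $\lesssim1$. Let $c(u,w)=O_*(\eta\ep m_j)$ vanish for $|u|\ge C_0$, where $\eta$ is a constant. Then there are functions $\psi(v,w)$ and $\varphi(u,w)$, both tame of size $\eta\ep$, such that $\widetilde\chi\psi=O_*(\eta W)$, $\varphi=O_*(\eta\ep m_j)$, and
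\begin{equation}\label{eq:counter}
c+\int_\T\frac{\widetilde\chi\,\psi(\gamma_s,w)}\mu\,dq+\varphi=0 .
\end{equation}
They vanish for $|v|\ge C_0$ and $|u|\ge C_0$ respectively, and at every $w$ for which $c(\cdot,w)\equiv0$.
\end{lemma}

\begin{proof}
We suppress $w$; the same estimates apply to $w$-derivatives. Put $F=-\pi^{-1}\,\mathsf k*c'$. Then, with $r=\ep+|z|$,
\begin{equation}\label{eq:half}
|F^{(l)}(z)|\lesssim\eta\ep m_j\,r^{-1/2-l}.
\end{equation}
To see this, split $\mathsf k$ smoothly into parts supported in $y\le r/2$ and $y\ge r/4$. For the first part use $|c^{(l+1)}(z-y)|\lesssim\eta\ep m_jr^{-1-l}$. For the second, move all $l+1$ derivatives onto the kernel.

Next define
\[
F_1(e)=\frac1\pi\left(F(e)+e\int_0^1F'(e\tau)\big((1-\tau)^{-1/2}-1\big)\,d\tau\right).
\]
This is Abel's inversion formula: $\mc AF_1=F$. One checks it on monomials using the beta function, and it extends to smooth functions by $C^1$ approximation. The function $F_1$ also satisfies \eqref{eq:half}. Indeed $\ep+|e|\tau\ge\tau(\ep+|e|)$, and $\tau^{-3/2}((1-\tau)^{-1/2}-1)$ is integrable.

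Let $\zeta_1$ equal $1$ on $[-3/2,3/2]$ and be supported in $(-2,2)$. Define
\[
\psi=(\zeta_1F_1/f_s)\circ E_s .
\]
By Lemma~\ref{lem:profile}(a) and (b), $|\partial_v^l\psi|\lesssim\eta Wh^{-l}$, with the weights of that lemma. So $\psi$ has the stated properties. Define $\varphi$ by \eqref{eq:counter}. Lemma~\ref{lem:cohom} gives $\varphi=O_*(\eta\ep m_j)$, which implies tameness for $|u|\ge1/8$.

For $|u|\le1/8$ we have
\[
\mathsf k*\mc A\widehat\psi=\mathsf k*F=-\pi^{-1}(\mathsf k*\mathsf k)'*c .
\]
The function $\mathsf k*\mathsf k$ has compact support, is smooth away from $0$, and equals $\pi$ for small $y>0$. So $\pi^{-1}(\mathsf k*\mathsf k)'$ is the Dirac mass plus a fixed smooth function with compact support. Therefore $c+\mathsf k*\mc A\widehat\psi$ is tame of size $\eta\ep$. By Lemma~\ref{lem:average}, so is $\varphi$.
\end{proof}

\section{Passing from one model to the next}\label{sec:step}

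We now replace $H_j$ by $H_{j+1}$ near $w=0$, by a perturbation that is small in $C^d$ and creates no periodic solutions.

\begin{proposition}\label{prop:step}
For every $d\ge1$ there is $\delta=\delta(d)>0$, and for every $k$ there is $J(d,k)$, with the following property. Let $(k_i)$ be admissible, and suppose that
\[
j\ge J(d,k),\qquad k_j\le k,\qquad m_j\ge\ep^\delta,\qquad\text{where }\ep=2^{-j}.
\]
Then there is a generating function $V$, vanishing for $|u|\ge C_0$, such that:
\begin{description}
\item{(a)} $V=V_j$ near $\{|w|\ge1/j\}$, and $V=V_{j+1}$ near $\{|w|\le1/(j+1)\}$.
\item{(b)} $\|H_V-H_j\|_{C^d}\le\ep^{1/2}$.
\end{description}
\end{proposition}

The number $\delta\in(0,1/2)$ is chosen at the end of the proof. In this section the constants in $\lesssim$ may also depend on $d,\delta,k$, and $j$ is large in terms of these. The exponents of $m_j^{-1}$ in the definition of tameness still depend only on the order of the derivative.

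\subsection{An approximate solution}

Choose $s(w)\in[j,j+1]$, with all derivatives $\lesssim1$, which equals $j$ for $|w|\ge1/j$ and $j+1$ for $|w|\le1/(j+1)$. We require $ds$ to be supported in the middle third of the shell $1/(j+1)\le|w|\le1/j$. Write $g=g_{s(w)}$, and evaluate $\mu$ at $s=s(w)$. Put
\[
j'=\lfloor\delta j\rfloor,\qquad\kappa=m_{j'}^3,\qquad\omega(q,u)=\nabla V_{j'},\qquad\Delta=\nabla V_{s(w)}-\omega .
\]
By \eqref{eq:mass}, $m_j^3\le\kappa\le C\ep^{3\delta/k}$. The numbers $\ep$ and $\rho$ decrease from stage to stage, so an $O_*$ estimate with constant weight at an earlier stage also holds at stage $j$. Summing \eqref{eq:dV} over stages therefore gives
\begin{equation}\label{eq:omega}
\Delta=O_*(\kappa),\qquad\omega=O_*(1),\qquad|\partial_{q,u}^\beta\omega|\lesssim\ep^{-\delta|\beta|}.
\end{equation}
The last estimate uses only the stages before $j'$.

A {\em correction of size $\eta$} is a triple $\mc T=(U(q,u,w),\psi(v,p),\varphi(u,p))$, vanishing for $|u|,|v|\ge C_0$, such that
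\[
\partial_tU=O_*(\eta W/\mu),\quad\nabla U=O_*(\eta m_j^3),\quad\widetilde\chi\psi=O_*(\eta W),\quad\varphi=O_*(\eta\ep m_j),
\]
and such that $\psi$ and $\varphi$ are tame of size $\eta\ep$. By \eqref{eq:weights}, $\partial_tU=O_*(\eta h)$. Given $\mc T$, define
\begin{align*}
K(q,v,p,u)&=G_{s(p)}(q,v)+\widetilde\chi(q)\psi(v,p)+b(q)\big(A_{s(p)}(u)+\varphi(u,p)\big),\\
R(\mc T)&=K(q,\;g+\partial_tU,\;w+\Delta+\nabla U,\;u)-u .
\end{align*}
Thus $R(\mc T)$ is the error in a Hamilton--Jacobi equation for $V_{s(w)}+U$. If $\mc T$ has size $\kappa$, then $\partial_pK=O_*(W)$. For $\mc T=0$ we have $K(q,g,w,u)=u$, so \eqref{eq:omega} and the substitution rule give
\begin{equation}\label{eq:R0}
R(0)=O_*(\kappa W).
\end{equation}

\subsection{Improving the approximation}

In this subsection primes label a second correction and do not denote derivatives.

\begin{lemma}\label{lem:iterate}
Let $\mc T$ have size $\kappa$, and suppose that $R(\mc T)=O_*(\eta W)$ with $\eta\le\kappa$. Then there is a correction $\mc T'$ of size $\eta$ such that $R(\mc T+\mc T')=O_*(\eta\kappa W)$. It vanishes at every value of $w$ for which $R(\mc T)(\cdot,\cdot,w)\equiv0$.
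\end{lemma}

\begin{proof}
Write $R=R(\mc T)$, which vanishes for $|u|\ge C_0$. By Lemma~\ref{lem:cohom}, we can apply Lemma~\ref{lem:counter} to $c=\int(R/\mu)\,dq$ to obtain $\psi'$ and $\varphi'$. Put
\[
F=-\big(R+\widetilde\chi\,\psi'(g,w)+b\,\varphi'(u,w)\big)/\mu=O_*(\eta W/\mu).
\]
We have $g=\gamma_s$ on the support of $\widetilde\chi$, and $\mu=1$ on the support of $b$. So $F$ has mean zero by \eqref{eq:counter}. Let $U'=\mc IF$. By Lemma~\ref{lem:cohom}, $\mc T'=(U',\psi',\varphi')$ has size $\eta$, and
\begin{equation}\label{eq:linear}
R+\mu\,\partial_tU'+\widetilde\chi\,\psi'(g,w)+b\,\varphi'(u,w)=0 .
\end{equation}

For $\tau\in[0,1]$, let $K_\tau$ be the function $K$ associated with $\mc T+\tau\mc T'$. In $R(\mc T+\tau\mc T')$ it is evaluated at
\[
v_\tau=g+O_*(\kappa h),\qquad p_\tau=w+O_*(\kappa).
\]
We have
\[
\frac d{d\tau}R(\mc T+\tau\mc T')=\partial_vK_\tau\,\partial_tU'+\partial_pK_\tau\cdot\nabla U'+\widetilde\chi\,\psi'(v_\tau,p_\tau)+b\,\varphi'(u,p_\tau).
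\]
We estimate these terms using the fundamental theorem of calculus and the substitution rule.

For the first term, note that $\partial_v^2G_s=O_*(\mu/h)$, $\partial_v\partial_sG_s=O_*(W/h)$, and $\widetilde\chi\,\partial_v(\psi+\tau\psi')=O_*(\kappa W/h)$. Since $W/h\lesssim\mu$, this gives $\partial_vK_\tau=\mu+O_*(\kappa\mu)$ at $(v_\tau,p_\tau)$. So the first term is $\mu\,\partial_tU'+O_*(\eta\kappa W)$.

The second term is $O_*(\eta m_j^3W)$, and $m_j^3\le\kappa$. In the last two terms, replacing $(v_\tau,p_\tau)$ by $(g,w)$ makes an error $O_*(\eta\kappa W)$. Now integrate in $\tau$ and use \eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Start from \eqref{eq:R0} and apply Lemma~\ref{lem:iterate} $n$ times, where $n$ depends only on $d,\delta,k$ and is specified below. We obtain a correction $\mc T=(U,\psi,\varphi)$ of size $\kappa$ with $R=R(\mc T)=O_*(\kappa^{n+1}W)$. Put $V=V_{s(w)}+U$.

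The error of a correction vanishes at $w$ whenever $s$ is constant, and the correction is zero, on a ball about $w$ of radius greater than $\sup|\Delta|$. So each step enlarges the support in $w$ by $\lesssim\kappa$. For $j$ large, all the corrections are supported in the interior of the shell. This proves (a).

We next check that $V$ is a generating function. We have $v=g+\partial_tU$ and $p=w+\omega+\Delta+\nabla U$. By \eqref{eq:weights} and \eqref{eq:omega},
\[
|\partial_uv-\partial_ug|\lesssim\frac\kappa\mu,\qquad|\partial_wv|\lesssim\frac\ep\mu,\qquad\|\partial_wp-\mathrm{id}\|\lesssim\kappa,\qquad|\partial_up|\lesssim\ep^{-\delta}+\frac\kappa\ep .
\]
Since $\partial_ug\ge1/(2\mu)$, the expression \eqref{eq:schur} is at least $1/(4\mu)$ for $j$ large. So Lemma~\ref{lem:gen}(b) applies.

The Jacobian determinant of $\Phi_V$ is $\gtrsim1$, and its derivatives of order $l$ are $\lesssim\ep^{-l}$. Hence the derivatives of $\Phi_V^{-1}$ up to order $d$ are $\lesssim\ep^{-C(d)}$. Since $\kappa\le C\ep^{3\delta/k}$, we can fix $n$ so that $\widetilde R=R\circ\Phi_V^{-1}$ satisfies $\|\widetilde R\|_{C^d}\lesssim\ep$.

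It remains to prove (b). Write
\[
K\big(q,v,p-\omega(q,u),u\big)=K_j(q,v,u)+F(q,v,p,u),\qquad K_j=G_j+bA_j(u).
\]
By Lemma~\ref{lem:cancel}, summed over the earlier stages, $K_j-v$ is tame of size $1$. By the same lemma, $K-K_j$ is tame of size $\ep$. Using \eqref{eq:omega} and $m_j\ge\ep^\delta$, we get
\[
\|K_j-v\|_{C^{d+1}}\lesssim\ep^{-C_1\delta},\qquad\|F\|_{C^{d+1}}\lesssim\ep^{1-C_1\delta},
\]
where $C_1$ depends only on $d$. Assume that $C_1\delta<1$. For $\tau\in[0,1]$, consider the equation
\[
u=K_j(q,v,u)+\tau\big(F(q,v,p,u)-\widetilde R(q,v,p)\big).
\]
The $u$-derivative of the right side has absolute value at most $3/4$. So there is a unique solution $u=H^\tau(q,v,p)$. We have $H^0=H_j$ by \eqref{eq:Hs}, and $H^1=H_V$ by the definition of $R$.

Implicit differentiation bounds the derivatives of $H^\tau$ of orders $1,\dots,d$ by a polynomial in the above norms. Also
\[
\partial_\tau H^\tau=\frac{F-\widetilde R}{1-\partial_u(K_j+\tau F)} .
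\]
Hence $\|H_V-H_j\|_{C^d}\lesssim\ep^{1-C_2\delta}$, where $C_2\ge C_1+1$ depends only on $d$. Take $\delta=1/(4C_2)$. Then (b) holds for $j$ sufficiently large.
\end{proof}

\section{Passing to the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We first choose the admissible sequence. Let $J(k)$ be an increasing function with $J(k)\ge2^k$ and $J(k)\ge J(d,k)$ for all $d\le k$. Let $k_j$ be the largest $k\ge10$ with $J(k)\le j$, or $k_j=10$ if there is none. This sequence is admissible and tends to infinity. Consequently $j^{-1}\log m_j\to0$.

So for each $d$, Proposition~\ref{prop:step} applies with $k=k_j$ for all large $j$. We obtain $j_0$, integers $d_j\to\infty$, and generating functions $V^j$ for $j\ge j_0$, which satisfy part (a) of the proposition and
\begin{equation}\label{eq:sum}
\|H_{V^j}-H_j\|_{C^{d_j}}\le2^{-j/2}.
\end{equation}

To begin the construction, let $V^*=\chi_1(|w|/\Lambda)V_{j_0}$, where $\Lambda$ is large. Then $\partial_uv$ is a convex combination of $1$ and $\partial_ug_{j_0}$, and $\partial_up$ is bounded. Also $\partial_wv$ and $\partial_wp-\mathrm{id}$ are $O(1/\Lambda)$. By Lemma~\ref{lem:gen}(b), $V^*$ is a generating function. It has compact support, so $H_{V^*}-v$ does too. Define
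\[
H=H_{V^*}+\sum_{j\ge j_0}(H_{V^j}-H_j).
\]
By \eqref{eq:sum}, $H$ is smooth.

Let $\Omega_j=\Phi_{V_j}(\{|w|\le1/j\})$. By Proposition~\ref{prop:step}(a), $\Phi_{V^j}$ maps $\{|w|\le1/j\}$ onto $\Omega_j$, and $\{|w|\le1/(j+1)\}$ onto $\Omega_{j+1}$. The $j$th term of the series is supported in $\Omega_j\cap\{|v|\le C_0\}$, and equals $H_{j+1}-H_j$ near $\Omega_{j+1}$. Thus the sets $\Omega_j$ are nested, and $H-v$ has compact support. By induction, the partial sum preceding the $j$th term equals $H_j$ near $\Omega_j$.

It follows that $H=H_{V^j}$ near each point of $\Omega_j\setminus\Omega_{j+1}$, and $H=H_{V^*}$ off $\Omega_{j_0}$. By Lemma~\ref{lem:gen}(a), these sets are unions of invariant tori without periodic solutions. So all periodic solutions lie in $\Omega=\bigcap_j\Omega_j$.

The fiber of $\Omega_j$ over a point $(q,v)$ is a closed disk of radius $1/j$, centered on $\{p_2=0\}$. Hence $\Omega$ has exactly one point over each $(q,v)$, and $p_2=0$ there. Since $H_{j+1}-H_j$ does not depend on $p$, it also satisfies \eqref{eq:sum}. So $H_j$ converges in $C^\infty$ to a function $H_\infty(q,v)$, and $H$ agrees with $H_\infty$ to infinite order along $\Omega$.

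In particular $E_j$ converges in $C^\infty$ to a function $E_\infty$. We claim that $E_\infty'(v)$ vanishes exactly when $v=0$. First, $E_j'(0)\lesssim\rho^2$, so $E_\infty'(0)=0$ by \eqref{eq:mass}. Next, \eqref{eq:dn} gives $|\partial_sn_s|\lesssim m_j$, so $n_j$ converges uniformly to a continuous function vanishing at $0$. If $v\ne0$, then $E_j(v)$ therefore stays away from $0$. There $n_j'$ is uniformly bounded, as noted in \S\ref{sec:profile}, so $E_\infty'(v)>0$.

Thus $\partial_vH_\infty\ge0$, with equality only in the boxes, at the points where $x=v=0$ and $|t|\le1$. On $\Omega$ we have $\dot q=(\partial_vH_\infty)\,a$. Since $a$ has irrational slope, $\partial_vH_\infty$ vanishes along any periodic solution. Then $0=\dot v=\mp2t$. So the solution is the point of $\Omega$ over some $(q_i,0)$.

Conversely, near $(q_i,0)$ the function $H_\infty$ equals $\pm(t^2\pm vx^2+E_\infty(\pm v))$ in the coordinates of the box. We have $E_\infty''(0)=0$, since $E_\infty'$ has a minimum at $0$. So these $\ell$ points are critical points of $H$ with Hessian $\pm2\,dt^2$.
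\end{proof}

\section{Closed manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Identify the quotient of the torus by the kernel of the action with $\T$. Let $\mc H_0$ be a Hamiltonian generating the action of $a$. Its critical points are the $N_0$ fixed points of the torus.

Let $2n=\dim M$. By the local normal form for Hamiltonian actions \cite{GS}, a free orbit has an invariant neighborhood $\mc N$ which is equivariantly symplectomorphic to a neighborhood of $\T\times\{0\}\times\{0\}$ in $T^*\T\times\C^{n-2}$. In these coordinates $\mc H_0=v+\text{const}$. Let $z$ be the coordinate on $\C^{n-2}$, and let $H$ be given by Theorem~\ref{thm:local}. For $c>0$ small, replace $v$ in $\mc H_0$ by
\[
c\,H\big(q,\;v/c,\;p_1/c,\;|z|^2/c\big).
\]
This changes $\mc H_0$ only on a compact subset of $\mc N$, and defines a smooth function $\mc H$ on $M$.

The flow of $\mc H$ preserves $\mc N$. On $\mc N$ it preserves $|z|^2$ and covers the flow of $H$. Since $p_2=0$ on the periodic solutions of $H$, the only periodic orbits of $\mc H$ in $\mc N$ are $\ell$ critical points. Their Hessians are multiples of $dt^2$, so their linearized flows are unipotent.

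(a) A nonconstant periodic orbit of $\mc H$ is an orbit of $\mc H_0$. If its period is $T$, then $Ta$ lies in a proper closed subgroup of $\T$, and hence in the kernel of a nontrivial character. So only countably many periods occur. Choose $\tau>0$ which is not a rational multiple of any of them. The periodic points of the time $\tau$ map of $\mc H$ are exactly the $N_0+\ell$ critical points.

(b) Let $R_\alpha$ be the Reeb vector field, and let $a_Y$ be the vector field on $Y$ generated by $a$. Take $\mc H_0=\alpha(a_Y)$. For $\delta>0$ small, consider the contact form $\alpha/(1+\delta\mc H)$. Its Reeb flow covers the Hamiltonian flow of $\delta\mc H$. So its simple Reeb orbits over $\mc N$ are the fibers over the $\ell$ new critical points, and these are totally degenerate.

Over $M\setminus\mc N$, the Reeb vector field is $R_\alpha+\delta a_Y$. For all but countably many $\delta$, this generates a dense subgroup of the product of $S^1$ with the torus. Its closed orbits are then the one-dimensional orbits of that product. These are the fibers over the $N_0$ fixed points.
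\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:reeb} and \ref{thm:ham} and Corollary~\ref{cor:all}]
For $n\ge3$, let the two-torus act diagonally on $\C^n$ with weights
\[
(0,0),\ (1,0),\ (0,1),\ (0,2),\ \dots,\ (0,n-2).
\]
The induced action on $\C P^{n-1}$ is effective and has $n$ fixed points. With $n=3$ and $\ell=N-3$, Theorem~\ref{thm:general}(a) gives Theorem~\ref{thm:ham}.

Now apply part (b) to the unit sphere $S^{2n-1}$. The form $\alpha/(1+\delta\mc H)$ is the pullback of the Liouville form under the embedding $z\mapsto z/\sqrt{1+\delta\mc H}$. For small $\delta$ the image is $C^\infty$-close to the unit sphere, and hence strictly convex. Near its $n$ original orbits it coincides with an ellipsoid, which is irrational for our choice of $\delta$. This proves Theorem~\ref{thm:reeb} and the first statement of Corollary~\ref{cor:all}.

Finally, let $Y$ be the unit cotangent bundle of the round $S^n$, with $n\ge3$. Then $M$ is the space of oriented great circles. Choose a two-torus in $SO(n+1)$ that rotates $\lceil n/2\rceil$ orthogonal planes, with weights that are nonzero and distinct up to sign. Its action on $M$ has finite kernel, and its fixed points are the $2\lceil n/2\rceil$ oriented great circles in these planes. For small $\delta$, the radial graph of $1/(1+\delta\mc H)$ over $Y$ is fiberwise strictly convex. It is therefore the unit cotangent bundle of a Finsler metric. The prime closed geodesics of this metric are the simple Reeb orbits counted by Theorem~\ref{thm:general}(b).
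\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M. Abreu and L. Macarini, {\em Multiplicity of closed Reeb orbits on contact manifolds with periodic equivariant symplectic homology}, arXiv:2607.01219.

\bibitem{AGZ} P. Albers, H. Geiges and K. Zehmisch, {\em Reeb dynamics inspired by Katok's example in Finsler geometry}, Math. Ann. 370 (2018).

\bibitem{AK} D. Anosov and A. Katok, {\em New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem{Ci} K. Cieliebak, {\em Symplectic boundaries: creating and destroying closed characteristics}, Geom. Funct. Anal. 7 (1997).

\bibitem{CGG2} E. \c{C}ineli, V. Ginzburg and B. G\"urel, {\em On the Hofer--Zehnder conjecture for Reeb flows without symmetry}, arXiv:2611.17542.

\bibitem{CGHHL} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, {\em Contact three-manifolds with exactly two simple Reeb orbits}, Geom. Topol. 27 (2023).

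\bibitem{CGHHL2} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, {\em Proof of Hofer-Wysocki-Zehnder's two or infinity conjecture}, arXiv:2310.07636.

\bibitem{DH} J. Duistermaat and G. Heckman, {\em On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. 69 (1982).

\bibitem{Fr} J. Franks, {\em Geodesics on $S^2$ and periodic points of annulus homeomorphisms}, Invent. Math. 108 (1992).

\bibitem{GS} V. Guillemin and S. Sternberg, {\em Symplectic techniques in physics}, Cambridge University Press, 1984.

\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, {\em The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998).

\bibitem{HZ} H. Hofer and E. Zehnder, {\em Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{Ka} A. Katok, {\em Ergodic perturbations of degenerate integrable Hamiltonian systems}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

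\bibitem{LO} L. Liu and Y. Ou, {\em Three elliptic closed characteristics on the non-degenerate compact convex hypersurfaces in $\R^6$}, arXiv:2603.12656.

\bibitem{Mo} J. Moser, {\em Convergent series expansions for quasi-periodic motions}, Math. Ann. 169 (1967).

\bibitem{Ox} J. Oxtoby, {\em Stepanoff flows on the torus}, Proc. Amer. Math. Soc. 4 (1953).

\bibitem{Ru} H. R\"ussmann, {\em On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus}, Lecture Notes in Physics 38, Springer, 1975.

\bibitem{Sh} E. Shelukhin, {\em On the Hofer--Zehnder conjecture}, Ann. of Math. 195 (2022).

\bibitem{WHL} W. Wang, X. Hu and Y. Long, {\em Resonance identity, stability, and multiplicity of closed characteristics on compact convex hypersurfaces}, Duke Math. J. 139 (2007).

\bibitem{Zi} W. Ziller, {\em Geometry of the Katok examples}, Ergodic Theory Dynam. Systems 3 (1983).

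\end{thebibliography}

\end{document}
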